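\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\1}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\db}[1]{\frac{\dd #1}{2\pi\ii}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Multi-point distribution of the Airy sheet at non-crossing points}
\author{Claude}
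\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an explicit formula for the joint distribution of the values $\cS(x_1,y_1),\dots,\cS(x_m,y_m)$ of the Airy sheet when the $x_i$ and the $y_i$ are in the same order. The formula is a finite sum of integrals of Fredholm determinants. Combined with shift invariance, which treats the opposite order, it gives all two-point distributions of the Airy sheet. It also gives all finite-dimensional distributions of the diagonal process $x\mapsto\cS(x,x)$. We derive it from the joint law of the lengths and starting points of several geodesics. That law is computed for TASEP by a Bethe ansatz with one auxiliary contour integral for each geodesic.
\end{abstract}
\maketitle

\section{Introduction}

The Airy sheet $\cS(x,y)$ is the scaling limit of last passage times in the Kardar--Parisi--Zhang (KPZ) class when both the starting point $x$ and the endpoint $y$ vary. It was proposed in \cite{CQR} and constructed in \cite{DOV}, where it is the building block of the directed landscape. It describes the joint evolution of all initial conditions under the same noise.

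For a single initial condition, exact formulas are available in great generality. The fixed-time law was found in \cite{MQR}. Multi-time laws were found on the line in \cite{JR,Liu1} and on a ring in \cite{BL19,BL21,Liao,BLL}. Much less is known about the sheet. The formula of \cite{MQR} gives the probability of events of the form
\begin{equation}\label{eq:rankone}
\{\cS(x,y)\le g(y)-f(x)\text{ for all }x,y\}.
\end{equation}
As pointed out in \cite{MQR}, it does not provide the probabilities $\PP(\cS(x_i,y_i)\le h_i,\ 1\le i\le m)$. Shift invariance \cite{BGW,Dau} reduces these to the Airy$_2$ process when the $x_i$ and the $y_i$ are in opposite orders, so that the geodesics must cross. When they are in the same order, the geodesics may merge or stay apart. To our knowledge no formula was known in this case, even for $m=2$.

The goal of this paper is to solve the non-crossing case. The main results are the following.
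\begin{enumerate}
\item For every $m$, and $x_1>\dots>x_m$, $y_1>\dots>y_m$, we compute the joint distribution function of $\cS(x_1,y_1),\dots,\cS(x_m,y_m)$. In particular the two-point distribution of the Airy sheet is now explicit at every pair of points.
\item For an initial condition made of finitely many narrow wedges, we compute the joint law of the heights at finitely many points and the starting points of any number of geodesics with distinct starting points. Earlier formulas locate one point of one geodesic: a free endpoint in \cite{MFQR,Sche}, or an interior point in \cite{Liu2}. For a relation between coalescence and height covariances see \cite{GQX}.
\item Both results come from a transition probability formula for TASEP in which each particle records the starting point of its geodesic. It interpolates between the determinants of Sch\"utz \cite{Schu} and of Karlin and McGregor.
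\end{enumerate}
We do not obtain all finite-dimensional distributions of the sheet. Configurations that contain both crossing and non-crossing pairs remain open in general. This includes the joint law of all four values $\cS(x_s,y_r)$, $s,r\in\{1,2\}$.

The method parallels Liao's solution of discrete time periodic TASEP \cite{Liao}, which builds on the work of Baik and Liu \cite{BL18,BL19,BL21}. There the Kolmogorov equation is replaced by a free equation with two-body boundary conditions. The condition that closes the ring is met by a determinant depending on an auxiliary parameter, and a contour integral in this parameter restores the initial condition. The determinant is then converted into a Fredholm determinant under the integral sign. Our argument has analogous steps. Here the additional boundary conditions come from geodesics instead of a ring, and each geodesic has its own parameter.

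The dependence on these parameters is that of the nested Bethe ansatz \cite{Yang}, which was used for a defect particle in \cite{DE}. Related transition probabilities for multi-species exclusion processes appear in \cite{CS,TW,dGMW}. Two further observations make the method reach the Airy sheet. Geodesics with distinct starting points contribute the minors of a single matrix. Moreover, by the quadrangle inequality, a non-crossing joint distribution function is an integral over $f$ of densities attached to the events \eqref{eq:rankone}.

\subsection*{Outline of the paper}
Section~\ref{sec:results} states the results. Section~\ref{sec:trans} proves the transition probability formula. In Section~\ref{sec:finite} we pass to Brownian last passage percolation and to Fredholm determinants. Section~\ref{sec:asym} contains the asymptotic analysis, and Section~\ref{sec:final} completes the proof of the main theorem.

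\section{Models and main results}\label{sec:results}

Let $W_l$, $l\in\mathbb Z$, be independent two-sided standard Brownian motions. For $t\le t'$ and $i\le j$ set
\begin{equation}\label{eq:lpp}
W[(t,i)\to(t',j)]=\sup_{t=t_{i-1}\le t_i\le\dots\le t_j=t'}\ \sum_{l=i}^j\big(W_l(t_l)-W_l(t_{l-1})\big).
\end{equation}
We use three known facts.
\begin{enumerate}[(F1)]
\item \cite[Theorem 1.5]{DOV} Write $(x,t)_n=(t+2xn^{-1/3},\lfloor tn\rfloor)$. Then
\[
n^{1/6}\Big(W[(x,t)_n\to(y,t')_n]-2(t'-t)\sqrt n-2(y-x)n^{1/6}\Big)
\]
converges in law, uniformly on compact subsets of $\{t<t'\}$, to a continuous random function $\mathcal L(x,t;y,t')$. The Airy sheet is $\cS(x,y)=\mathcal L(x,0;y,1)$.
\item \cite{DOV} If $x\ge x'$ and $y\ge y'$, then $\cS(x,y)+\cS(x',y')\ge\cS(x,y')+\cS(x',y)$.
\item For fixed $y$, the process $x\mapsto\cS(x,y)+(x-y)^2$ is an Airy$_2$ process \cite{DOV}. Its values have no atoms, and neither do its increments \cite{CH}.
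\end{enumerate}
Throughout the paper we fix $m\ge2$ and points labelled from right to left,
\[
x_1>\dots>x_m,\qquad y_1>\dots>y_m.
\]

\subsection{Multi-point distribution of the Airy sheet}
The formulas involve a Fredholm determinant $F(f,g)$, where $f,g\in\R^m$, and commuting operations $\sD_{s,r}$. Each operation inserts a rational factor into the kernel and integrates over the parameter of that factor. Both are defined in Section~\ref{sec:def}.

\begin{theorem}[Non-crossing multi-point distribution]\label{thm:main}
For every $h\in\R^m$,
\begin{equation}\label{eq:main}
\PP\Big(\bigcap_{s=1}^m\{\cS(x_s,y_s)\le h_s\}\Big)=\int_{\R^{m-1}}(\mathsf LF)(f,f+h)\,\dd f_2\cdots\dd f_m,
\end{equation}
where $f_1=0$ and
\[
\mathsf L=\det\Big[\sD_{s,r}-\sum_{r<l\le s}\partial_{g_l}\Big]_{s,r=1}^{m-1}.
\]
The integrand is nonnegative.
\end{theorem}

For $m=2$ we have $\mathsf L=\sD_{1,1}$, and the theorem reads as follows. The vertical lines $\Gamma,\Lambda_1,\Lambda_2$ are those of Section~\ref{sec:def}.

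\begin{corollary}[Two-point distribution]\label{cor:two}
For $x_1>x_2$ and $y_1>y_2$,
\[
\PP\big(\cS(x_1,y_1)\le h_1,\ \cS(x_2,y_2)\le h_2\big)=\int_\R\dd c\int_\Gamma\db u\,\big[\det(I-K_{c,u+1})-\det(I-K_{c,u-1})\big].
\]
Here $K_{c,u}(w,w')=\int_{\Lambda_2}B(w,v)A(w',v)\db v$ acts on $L^2(\Gamma,\db w)$, with
\[
A(w,v)=\sum_{s=1}^2\frac{\varphi_s(w)}{\varphi_s(v)(w-v)}+\int_{\Lambda_1}\frac{\varphi_1(w)\varphi_2(\zeta)}{\varphi_1(\zeta)\varphi_2(v)(w-\zeta)(\zeta-v)}\db\zeta .
\]
The kernel $B$ is given by the same expression with $(\psi_2,\psi_1)$ in place of $(\varphi_1,\varphi_2)$, and
\begin{align*}
\varphi_1(z)&=(z-u)^{-1}e^{-z^3/6-x_1z^2},&\varphi_2(z)&=e^{-z^3/6-x_2z^2-cz},\\
\psi_1(z)&=(z-u)\,e^{-z^3/6+y_1z^2+h_1z},&\psi_2(z)&=e^{-z^3/6+y_2z^2+(h_2+c)z}.
\end{align*}
\end{corollary}

\begin{remark}
If $x_1\ge x_2$ and $y_1\le y_2$, then by \cite{BGW} the pair $(\cS(x_1,y_1),\cS(x_2,y_2))$ has the law of $(\cS(0,y_1-x_1),\cS(0,y_2-x_2))$. This is given by the Airy$_2$ process. Corollary~\ref{cor:two} covers all remaining pairs of points.
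\end{remark}

\subsection{Heights and starting points of geodesics}
For a real array $(S_{sr})_{s,r=1}^m$ and $f\in\R^m$, set
\begin{equation}\label{eq:H}
H_r=\max_{1\le s\le m}(f_s+S_{sr}),
\end{equation}
and let $\alpha(r)$ be the maximizing index when it is unique. For $S_{sr}=\cS(x_s,y_r)$, the number $H_r$ is the height at $y_r$ and time $1$ of the KPZ fixed point started from narrow wedges of heights $f_s$ at the points $x_s$. The geodesic to $y_r$ starts at $x_{\alpha(r)}$. By (F3), $\alpha$ is almost surely well defined.

\begin{theorem}[Joint law of heights and starting points]\label{thm:geo}
Let $S_{sr}=\cS(x_s,y_r)$ and $f\in\R^m$. Let $I=\{s_1<\dots<s_k\}$ and $J=\{r_1<\dots<r_k\}$ be subsets of $\{1,\dots,m\}$, with $k\ge0$. Then
\begin{equation}\label{eq:geo}
\PP\big(H_r\in\dd g_r\ (r\in J),\ H_r\le g_r\ (r\notin J),\ \alpha(r_l)=s_l\ (1\le l\le k)\big)=Q_{I,J}(f,g)\prod_{r\in J}\dd g_r,
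\end{equation}
where $Q_{I,J}=\det[\sP_{s,r}]_{s\in I,r\in J}\,F$ and the $\sP_{s,r}$ are defined in \eqref{eq:P}.
\end{theorem}

For $k=0$ this says that $F(f,g)=\PP(H\le g)$, which is a contour integral form of the formula of \cite{MQR}.

\subsection{Definition of $F$, $\sD_{s,r}$ and $\sP_{s,r}$}\label{sec:def}
Let $M=\max_s\max(|x_s|,|y_s|)$ and $\kappa=4M+4$. We use the upward oriented lines
\[
\Gamma=\{\Re z=-\kappa\},\qquad\Lambda_l=\{\Re z=\kappa+l\},\quad1\le l\le m.
\]
An \emph{insertion} is a triple $(s,r,u)$ with $1\le s,r\le m-1$ and $u\in(\Gamma+1)\cup(\Gamma-1)$. Given a list $\mathbf u=((s_l,r_l,u_l))_{l=1}^k$ of insertions, set
\begin{equation}\label{eq:phipsi}
\varphi_s(z)=e^{-z^3/6-x_sz^2-f_sz}\prod_{l:\,s\le s_l}\frac1{z-u_l},\qquad
\psi_r(z)=e^{-z^3/6+y_rz^2+g_rz}\prod_{l:\,r\le r_l}(z-u_l).
\end{equation}

\begin{definition}[The Fredholm determinant]\label{def:F}
For functions $\theta_1,\dots,\theta_q$ with $q\le m$, and for $z_0\in\Gamma$, $z_q\in\Lambda_m$, let
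\[
[\theta_1,\dots,\theta_q](z_0,z_q)=\int_{\Lambda_1}\db{z_1}\cdots\int_{\Lambda_{q-1}}\db{z_{q-1}}\ \prod_{l=1}^q\frac{\theta_l(z_{l-1})}{\theta_l(z_l)(z_{l-1}-z_l)}.
\]
Define
\[
A=\sum_{q=1}^m\ \sum_{a_1<\dots<a_q}[\varphi_{a_1},\dots,\varphi_{a_q}],\qquad
B=\sum_{q=1}^m\ \sum_{b_1>\dots>b_q}[\psi_{b_1},\dots,\psi_{b_q}],
\]
with all indices in $\{1,\dots,m\}$. Finally set
\[
K(w,w')=\int_{\Lambda_m}B(w,v)A(w',v)\db v,\qquad F(f,g;\mathbf u)=\det(I-K)_{L^2(\Gamma,\db w)}.
\]
For the empty list we write $F(f,g)$.
\end{definition}

\begin{definition}[The operations]\label{def:D}
For $1\le s_l,r_l\le m-1$, set
\begin{equation}\label{eq:D}
\sD_{s_1,r_1}\cdots\sD_{s_k,r_k}F=\int_{\Gamma^k}\ \sum_{\eta\in\{\pm1\}^k}\eta_1\cdots\eta_k\,F\big(f,g;((s_l,r_l,u_l+\eta_l))_{l=1}^k\big)\prod_{l=1}^k\db{u_l}.
\end{equation}
A polynomial in the commuting symbols $\sD_{s,r},\partial_{f_s},\partial_{g_r}$ acts on $F$ by linearity, with the derivatives applied last. We extend the notation to $0\le s,r\le m$ by
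\[
\sD_{0,r}=\sD_{s,m}=0,\qquad\sD_{s,0}=-\sum_{l\le s}\partial_{f_l}\quad(s<m),\qquad\sD_{m,r}=\sum_{l>r}\partial_{g_l},
\]
and we set
\begin{equation}\label{eq:P}
\sP_{s,r}=\sD_{s,r-1}-\sD_{s-1,r-1}-\sD_{s,r}+\sD_{s-1,r},\qquad1\le s,r\le m.
\end{equation}
\end{definition}

Proposition~\ref{prop:conv} shows that $K$ is trace class, and that \eqref{eq:D} converges absolutely and is entire in $(f,g)$.

\section{Transition probability}\label{sec:trans}

Consider integers $G_1\le\dots\le G_N$ carrying labels $\beta(1),\dots,\beta(N)$. Initially $G=X$ and $\beta(a)=a$. Each index $l$ has an independent Poisson clock $\mathcal N_l$ of rate one. When clock $l$ rings, one of two things happens.
\begin{itemize}
\item If $l=1$ or $G_{l-1}<G_l$, then $G_l$ decreases by one.
\item Otherwise the jump is blocked, and $\beta(l)$ is replaced by $\beta(l-1)$.
\end{itemize}
The points $G_l+l$ form a TASEP with jumps to the left.

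Let $L_t(a,b)$ be the last passage value \eqref{eq:lpp} from $(0,a)$ to $(t,b)$, with $-\mathcal N_l$ in place of $W_l$. Then
\begin{equation}\label{eq:anc}
G_b(t)=\max_{a\le b}\big(X_a+L_t(a,b)\big),\quad\text{and }\beta_t(b)\text{ is a maximizing index}.
\end{equation}
Indeed, a ring of clock $l$ replaces $L(a,l)$ by $\max(L(a,l)-1,L(a,l-1))$, where $L(l,l-1)=-\infty$. It changes no other value. So \eqref{eq:anc} follows by induction on the rings.

\subsection{The matrix $p$}
Let $\omega_1,\dots,\omega_N$ be nonzero and let $\sigma\in S_N$. Define $\omega'$ by $\omega'_{\sigma(a)}=\omega_a$. For $0\le i,j\le N$ set
\[
E_i(u)=\prod_{a\le i}\Big(1-\frac{\omega_a}u\Big),\quad E'_j(u)=\prod_{b\le j}\Big(1-\frac{\omega'_b}u\Big),\quad
\Phi_{ij}=\frac{E'_j}{E_i}=u^{i-j}\frac{\prod_{b\le j}(u-\omega_b')}{\prod_{a\le i}(u-\omega_a)}.
\]
Let $c_{ij}=\Res_{u=0}\Phi_{ij}$, and let $d_{ij}$ be the sum of the residues of $\Phi_{ij}$ at its nonzero poles. Both are Laurent polynomials in $\omega$, homogeneous of degree one. Expanding at infinity gives $c_{ij}+d_{ij}=\sum_{a\le i}\omega_a-\sum_{b\le j}\omega'_b$. For $1\le i,j\le N$ define
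\begin{equation}\label{eq:p}
\begin{aligned}
p_{ij}&=c_{i-1,j-1}-c_{i,j-1}-c_{i-1,j}+c_{ij}=d_{i,j-1}-d_{i-1,j-1}-d_{ij}+d_{i-1,j}\\
&=\Res_{u=0}\Big(\frac1{E_{i-1}}-\frac1{E_i}\Big)\big(E'_{j-1}-E'_j\big).
\end{aligned}
\end{equation}
Since $E_N=E_N'$, the boundary values of $d$ are
\begin{equation}\label{eq:bdry}
d_{0j}=d_{iN}=0,\qquad d_{i0}=\sum_{a\le i}\omega_a,\qquad d_{Nj}=\sum_{b>j}\omega'_b .
\end{equation}

\begin{lemma}[Properties of $p$]\label{lem:p}\leavevmode
\begin{enumerate}[(i)]
\item Exchange $\omega_{l-1}$ and $\omega_l$, keeping $\omega'$ fixed. The following are unchanged: each row of $p$ other than $l-1$ and $l$, the sum of rows $l-1$ and $l$, and row $l$ divided by $\omega_l$.
\item Exchange $\omega'_j$ and $\omega'_{j+1}$, keeping $\omega$ fixed. Each column of $p$ other than $j$ and $j+1$ is unchanged, and so is column $j$ divided by $\omega'_j$.
\item If $\sigma$ is the identity, then $p=\operatorname{diag}(\omega_1,\dots,\omega_N)$.
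\item If $\sigma(a)>a$, then $\omega_a^{\sigma(a)-a-1}$ times any minor of $p$ is a polynomial in $\omega_a$. If in addition $\sigma$ fixes $1,\dots,a-1$, this polynomial has degree at most $\sigma(a)-a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the second line of \eqref{eq:p} and the identities
\[
\frac1{E_{l-1}}-\frac1{E_l}=-\frac{\omega_l}{uE_l},\qquad E'_{j-1}-E'_j=\frac{\omega_j'}uE'_{j-1}.
\]
If $\sigma$ fixes $1,\dots,i$, then
\begin{equation}\label{eq:fix}
c_{ij}=-\sum_{i<b\le j}\omega'_b ,
\end{equation}
with an empty sum when $j\le i$. This gives (iii).

For (iv) we use two simple facts. The mixed difference in \eqref{eq:p} maps matrices of rank at most one to matrices of rank at most one. A minor of $C+tC'$ is affine in $t$ when $C'$ has rank at most one.

Fix the variables other than $\omega_a$, and let $\omega_a\to0$. For a small fixed $\epsilon$,
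\[
c_{ij}=\oint_{|u|=\epsilon}\Phi_{ij}(u)\db u-\Big(\Res_{u=\omega_a}\frac1{E_i}\Big)E'_j(\omega_a).
\]
The first term stays bounded. The second term is a matrix of rank at most one. Its $(i,j)$ entry vanishes unless $i\ge a$ and $j<\sigma(a)$. In that case the entry is $O(|\omega_a|^{i-j})$, and $i-j\ge a+1-\sigma(a)$. Hence every minor of $p$ is $O(|\omega_a|^{a+1-\sigma(a)})$, which proves the first claim.

Now suppose that $\sigma$ fixes $1,\dots,a-1$, and let $\omega_a\to\infty$. For $i\ge a$ the factor $1-\omega_a/u$ occurs in $\Phi_{ij}$ with exponent $0$ or $-1$, so $c_{ij}$ stays bounded. For $i<a$ we use \eqref{eq:fix}. Thus $c_{ij}=-\omega_a\1_{i<a}\1_{j\ge\sigma(a)}+O(1)$, and every minor of $p$ is $O(|\omega_a|)$.
\end{proof}

\subsection{The formula}

\begin{proposition}[Transition probability with labels]\label{prop:trans}
Let $X,Y\in\mathbb Z^N$ be weakly increasing. Let $\mathcal I=\{a_1<\dots<a_k\}$ and $\mathcal J=\{b_1<\dots<b_k\}$ be subsets of $\{1,\dots,N\}$. Then
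\begin{multline}\label{eq:trans}
\PP_X\big(G(t)\le Y,\ G_{b_l}(t)=Y_{b_l}\text{ and }\beta_t(b_l)=a_l\text{ for }1\le l\le k\big)\\
=\sum_{\sigma\in S_N}\sgn\sigma\oint\det p_{\mathcal I,\mathcal J}\prod_{a=1}^N\xi_a^{Y_{\sigma(a)}-X_a+\sigma(a)-a}\,\omega_a^{\sigma(a)-a-1}e^{t(\xi_a-1)}\frac{\dd\xi_a}{2\pi\ii\xi_a},
\end{multline}
where $\omega_a=1-1/\xi_a$ and the contours are circles $|\xi_a|=R>1$.
\end{proposition}

\begin{remark}
For $k=0$ this is the cumulative form of Sch\"utz's determinant. For $k=N$ no jump is blocked. The matrix $p$ is triangular, its determinant cancels the powers of $\omega_a$, and we recover the Karlin--McGregor formula.
\end{remark}

\begin{proof}
Fix $Y$ and $\mathcal J$. Let $U_{\mathcal I}(t,X)$ denote the right side, which is defined for all $X\in\mathbb Z^N$. Let $T_l$ be the shift $X_l\mapsto X_l-1$.

\emph{The backward equation.} Condition on the first ring. The left side of \eqref{eq:trans} solves the equation
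\[
\partial_tV_{\mathcal I}=\sum_l(\widetilde T_lV-V)_{\mathcal I},
\]
where $\widetilde T_l=T_l$ unless $l\ge2$ and $X_{l-1}=X_l$. In that blocked case the label $l$ disappears, and particles $l-1$ and $l$ both carry the label $l-1$. Therefore
\begin{equation}\label{eq:bc}
(\widetilde T_lV)_{\mathcal I}=
\begin{cases}
V_{\mathcal I},& l-1\notin\mathcal I,\ l\notin\mathcal I,\\
0,& l\in\mathcal I,\\
V_{\mathcal I}+V_{\mathcal I'},& l-1\in\mathcal I,\ l\notin\mathcal I,
\end{cases}
\end{equation}
where $\mathcal I'$ is $\mathcal I$ with $l-1$ replaced by $l$. The generator is a bounded operator on functions that are $O(R^{\sum|X_a|})$. Both sides of \eqref{eq:trans} belong to this class, so the solution is determined by its value at $t=0$.

\emph{Boundary conditions.} The shift $T_l$ multiplies the integrand by $\xi_l$. Hence $U$ solves the free equation $\partial_tU=\sum_l(T_l-1)U$. It remains to check that $T_lU=\widetilde T_lU$ when $X_{l-1}=X_l$.

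Use the variables indexed by the final positions $\sigma(a)$ as integration variables, and pair $\sigma$ with $\sigma\circ(l-1\ l)$. This reverses the sign and exchanges $\xi_{l-1}$ and $\xi_l$, while $\omega'$ is fixed. Since $\xi\omega=\xi-1$, the product over $a$ in \eqref{eq:trans} equals $(\xi_l-1)^{-1}$ times an invariant expression.

Write $\Delta_{\mathcal I}=\det p_{\mathcal I,\mathcal J}$. In the three cases of \eqref{eq:bc}, the integrand of $T_lU-\widetilde T_lU$ is that invariant expression multiplied by, respectively,
\[
\Delta_{\mathcal I},\qquad\frac{\Delta_{\mathcal I}}{\omega_l},\qquad
\Delta_{\mathcal I}-\frac{\Delta_{\mathcal I'}}{\xi_l-1}=(\Delta_{\mathcal I}+\Delta_{\mathcal I'})-\frac{\Delta_{\mathcal I'}}{\omega_l}.
\]
All three are invariant by Lemma~\ref{lem:p}(i). In the second case, if $l-1\in\mathcal I$, we first add row $l$ to row $l-1$. So the paired terms cancel.

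\emph{Initial condition.} Let $t=0$. By Lemma~\ref{lem:p}(iii), the identity permutation contributes
\[
\1_{\mathcal I=\mathcal J}\prod_{b\in\mathcal J}\1_{X_b=Y_b}\prod_{b\notin\mathcal J}\1_{X_b\le Y_b},
\]
which is the required value. For any other $\sigma$, let $a$ be the smallest index that it moves. Then $\sigma(a)>a$ and $a':=\sigma^{-1}(a)>a$.

By Lemma~\ref{lem:p}(iv), the integrand depends on $\xi_a$ through $\xi_a^{Y_{\sigma(a)}-X_a+\sigma(a)-a}$ times a polynomial in $1/\xi_a$ of degree at most $\sigma(a)-a$. So the $\xi_a$ integral vanishes if $Y_{\sigma(a)}>X_a$. Otherwise $Y_a\le Y_{\sigma(a)}\le X_a\le X_{a'}$, and the exponent $Y_a-X_{a'}+a-a'$ of $\xi_{a'}$ is negative. Laurent polynomials in $\omega_{a'}$ are analytic and bounded in $|\xi_{a'}|\ge R$. Sending that contour to infinity shows that the term vanishes.
\end{proof}

\section{Finite-time formula for Brownian last passage percolation}\label{sec:finite}

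Fix integers
\[
0=i_0<i_1<\dots<i_m=N,\qquad0=j_0<j_1<\dots<j_m=N,\qquad i_{m-1}<j_1.
\]
Write $s(a)=s$ if $i_{s-1}<a\le i_s$, and $r(b)=r$ if $j_{r-1}<b\le j_r$. We refer to these intervals as blocks. In this section we study the array
\begin{equation}\label{eq:array}
S_{sr}=W[(0,i_{s-1}+1)\to(1,j_r)].
\end{equation}

It is convenient to use a weak form of \eqref{eq:geo}. Let $O\subset\R^{2m}$ be open. We say that a random array \emph{has density $Q_{I,J}$ on $O$} if, for all $\chi\in C_c(O)$,
\begin{equation}\label{eq:weak}
\int Q_{I,J}\,\chi\,\dd f\,\dd g=\mathbb E\int\prod_{l=1}^k\1_{\alpha(r_l)=s_l}\prod_{r\notin J}\1_{H_r\le g_r}\ \chi(f,g)\big|_{g_J=H_J}\,\dd f\,\dd g_{J^c}.
\end{equation}
For a given array, ties in \eqref{eq:H} occur only for a null set of $f$. Hence the integral inside the expectation is a bounded continuous function of the array.

\subsection{A Toeplitz-like determinant formula}
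Let $O=\{f_1<\dots<f_m,\ g_1<\dots<g_m\}$. Sum the matrix $p$ over blocks:
\begin{equation}\label{eq:pbar}
\bar p_{sr}=\sum_{s(a)=s}\ \sum_{r(b)=r}p_{ab}=d_{i_s,j_{r-1}}-d_{i_{s-1},j_{r-1}}-d_{i_s,j_r}+d_{i_{s-1},j_r}.
\end{equation}
From now on $p$, $d$ and $\Phi$ are evaluated at $\omega=w$. For a family $P=P(\sigma,w)$ of Laurent polynomials, set
\[
\langle P\rangle=\sum_{\sigma\in S_N}\sgn\sigma\int_{(1+\ii\R)^N}P\prod_{a=1}^Nw_a^{\sigma(a)-a-1}e^{w_a^2/2+w_a(g_{r(\sigma(a))}-f_{s(a)})}\db{w_a}.
\]
The quantity $\langle1\rangle$ is the cumulative form of Warren's determinant \cite{War}.

\begin{proposition}\label{prop:brown}
The array \eqref{eq:array} has density $\langle\det\bar p_{I,J}\rangle$ on $O$.
\end{proposition}

\begin{proof}
Let $t=\epsilon^{-2}$ be an integer. Apply Proposition~\ref{prop:trans} with
\[
X_a=\lfloor f_{s(a)}/\epsilon\rfloor,\qquad Y_b=\lfloor g_{r(b)}/\epsilon\rfloor-t,\qquad b_l=j_{r_l},
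\]
and sum over $a_l$ in block $s_l$, for each $l$.

Put $\xi_a=e^{\epsilon w_a}$ with $\Re w_a=1$ and $|\operatorname{Im}w_a|\le\pi/\epsilon$. Then $\omega_a/\epsilon\to w_a$, and $|\omega_a|/\epsilon$ is comparable to $|w_a|$. Also $\xi_a^{-t}e^{t(\xi_a-1)}\to e^{w_a^2/2}$, with modulus at most $Ce^{-c|w_a|^2}$. The minor is homogeneous of degree $k$. By dominated convergence, $\epsilon^{-k}$ times the probability converges locally uniformly on $O$ to
\begin{equation}\label{eq:blocksum}
\sum_{s(a_1)=s_1,\dots,s(a_k)=s_k}\big\langle\det[p_{a_l,b_{l'}}]_{l,l'=1}^k\big\rangle,\qquad b_l=j_{r_l}.
\end{equation}

By Donsker's theorem, the array $\epsilon(L_t(i_{s-1}+1,j_r)+t)$ converges in law to \eqref{eq:array}. Since $L_t(a,b)$ is nonincreasing in $a$, \eqref{eq:anc} shows that $G_{j_r}$ is a maximum over the first lines of the blocks. It also shows that $s(\beta_t(j_r))$ is a maximizing block. The condition $G\le Y$ is equivalent to $G_{j_r}\le Y_{j_r}$ for all $r$. Testing against $\chi$ and passing to the limit, we find that \eqref{eq:blocksum} is the density of \eqref{eq:array}.

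It remains to extend the sum to all $b_l$ with $r(b_l)=r_l$. Suppose that some $b_l=j$ is not the last element of its block. Then $j+1$ lies in the same block, so it is not one of the $b_{l'}$. By Lemma~\ref{lem:p}(ii), the integrand is invariant under the exchange of $w'_j$ and $w'_{j+1}$. The terms $\sigma$ and $(j\ j+1)\circ\sigma$ therefore cancel. So the added terms vanish, and multilinearity gives $\langle\det\bar p_{I,J}\rangle$.
\end{proof}

We now bring the auxiliary integrals outside. Let $\delta>0$ and let $\widehat\Gamma$ be an upward vertical line in the left half-plane. Let $\gamma$ be a counterclockwise circle centred at $0$ that lies strictly to the right of $\widehat\Gamma+\delta$. For insertions with $u_l\in\widehat\Gamma\pm\delta$, set
\[
e_s(w)=e^{-wf_s}\prod_{l:\,s\le s_l}\Big(1-\frac w{u_l}\Big)^{-1},\qquad
e'_r(w)=e^{w^2/2+wg_r}\prod_{l:\,r\le r_l}\Big(1-\frac w{u_l}\Big),
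\]
and define
\begin{equation}\label{eq:Fhat}
\widehat F(f,g;\mathbf u)=\det\Big[\int_{\widehat\Gamma+\gamma}w^{b-a-1}e_{s(a)}(w)\,e'_{r(b)}(w)\db w\Big]_{a,b=1}^N .
\end{equation}
Here $\int_{\widehat\Gamma+\gamma}$ is the sum of the two integrals. The operations of Definition~\ref{def:D} act on $\widehat F$ in the same way as on $F$, with $\widehat\Gamma$ in place of $\Gamma$ and $u_l+\eta_l\delta$ in place of $u_l+\eta_l$.

\begin{proposition}\label{prop:toep}
We have $\langle\det\bar p_{I,J}\rangle=\det[\sP_{s,r}]_{s\in I,r\in J}\,\widehat F$.
\end{proposition}

\begin{proof}
Move each line $1+\ii\R$ to $\widehat\Gamma$, which adds an integral over $\gamma$. A minor of $\bar p$ is a sum of minors of $p$. By Lemma~\ref{lem:p}(iv), the integral over $\gamma$ vanishes for each $a$ with $\sigma(a)>a$. We integrate these variables over $\widehat\Gamma$ only.

Next expand $\det\bar p_{I,J}$ into monomials in the $d_{i_s,j_r}$, using \eqref{eq:pbar}. By \eqref{eq:bdry}, if $s$ or $r$ belongs to $\{0,m\}$, multiplication by $d_{i_s,j_r}$ acts on the integrand as the differential operator $\sD_{s,r}$. For $1\le s,r\le m-1$ we have
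\[
\Phi_{i_s,j_r}(u)=\prod_{a=1}^N\Big(1-\frac{w_a}u\Big)^{\1_{\sigma(a)\le j_r}-\1_{a\le i_s}}.
\]
Its nonzero poles are among the $w_a$ with $a\le i_s<j_r<\sigma(a)$, and these lie on $\widehat\Gamma$. Hence
\[
d_{i_s,j_r}=\int_{\widehat\Gamma}\big[\Phi_{i_s,j_r}(u+\delta)-\Phi_{i_s,j_r}(u-\delta)\big]\db u .
\]
The bracket is bounded by a polynomial in the $|w_a|$ times $(1+|u|)^{-2}$. So the $u$ integrals can be taken outside the $w$ integrals.

For fixed values of the $u$ variables and $\sigma(a)>a$, the integrand is analytic in $w_a$ inside $\gamma$. We may therefore restore the integrals over $\gamma$ that were dropped. All the $w_a$ are now integrated over $\widehat\Gamma+\gamma$ and the integrand is a product. The sum over $\sigma$ is the determinant \eqref{eq:Fhat}. Comparing \eqref{eq:pbar} with \eqref{eq:P} completes the proof.
\end{proof}

\subsection{Toeplitz-like determinant to Fredholm determinant}
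Let $\gamma_1,\dots,\gamma_m$ be \emph{clockwise} circles centred at $0$ with strictly decreasing radii, the first having the radius of $\gamma$.

\begin{lemma}\label{lem:fred}
The function $\widehat F(f,g;\mathbf u)$ equals the Fredholm determinant of Definition~\ref{def:F}, formed with the contours $\widehat\Gamma,\gamma_1,\dots,\gamma_m$ in place of $\Gamma,\Lambda_1,\dots,\Lambda_m$ and with
\[
\varphi_s(w)=w^{-i_{s-1}}e_s(w),\qquad\psi_r(w)=w^{j_r}e'_r(w).
\]
\end{lemma}

\begin{proof}
Call $w^{-a}e_{s(a)}$ the row functions and $w^{b-1}e'_{r(b)}$ the column functions. For a meromorphic function $\phi$ whose only possible pole on or inside $\gamma$ is $0$, let $[\phi]_-$ be its principal part at $0$. Define
\[
\Pi_s\phi=\varphi_s\,[\phi/\varphi_s]_-,\qquad\Pi'_r\phi=\psi_r\,[\phi/\psi_r]_-,
\]
and for $k\in\mathbb Z$ set
\[
R_k=\big(1-(1-\Pi_1)\cdots(1-\Pi_m)\big)w^{-k},\qquad C_k=\big(1-(1-\Pi'_m)\cdots(1-\Pi'_1)\big)w^{k-1}.
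\]
Clearly $R_k=0$ for $k\le0$ and $C_k=0$ for $k>N$.

Suppose that $\phi$ has a pole of order at most $i_s$. Then $\Pi_s\phi$ is a combination of the row functions of block $s$, and $(1-\Pi_s)\phi$ has a pole of order at most $i_{s-1}$. So for $1\le k\le N$, the function $R_k$ is a combination of row functions and $R_k-w^{-k}$ is analytic at $0$.

Similarly, suppose that $\phi=O(w^{j_{r-1}})$. Then $\Pi'_r\phi$ is a combination of the column functions of block $r$, and $(1-\Pi'_r)\phi=O(w^{j_r})$. So for $1\le k\le N$, the function $C_k$ is a combination of column functions and $C_k-w^{k-1}=O(w^N)$.

It follows that $\oint_\gamma R_kC_l\db w=\delta_{kl}$ for $1\le k,l\le N$. The contribution of $\gamma$ to the matrix in \eqref{eq:Fhat} is triangular with unit diagonal, because $e_s(0)=e'_r(0)=1$. Hence the two changes of basis have determinants whose product is one, and
\begin{equation}\label{eq:RC}
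\widehat F=\det\Big[\delta_{kl}+\int_{\widehat\Gamma}R_kC_l\db w\Big]_{k,l=1}^N .
\end{equation}

For $w$ outside a clockwise circle, Cauchy's formula gives
\[
-\Pi_s\phi(w)=\oint\frac{\varphi_s(w)}{\varphi_s(v)(w-v)}\,\phi(v)\db v ,
\]
and likewise for $\Pi'_r$. Expanding the products that define $R_k$ and $C_k$, we obtain
\[
A(w,v)=\sum_kR_k(w)v^{k-1},\qquad B(w,v)=\sum_kC_k(w)v^{-k},\qquad v\in\gamma_m .
\]
Since $\gamma_m$ is clockwise, $K(w,w')=-\sum_{k=1}^NC_k(w)R_k(w')$. Thus $\det(I-K)$ equals \eqref{eq:RC}.
\end{proof}

\begin{remark}\label{rmk:inv}
The determinant is unchanged if a single $\varphi_s$ or $\psi_r$ is multiplied by a nonzero constant. It is also unchanged if all $\varphi_s$ are multiplied, and all $\psi_r$ divided, by the same nonvanishing function, because this conjugates the finite rank kernel $K$. Finally, it is invariant under a common affine change of all the integration variables.
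\end{remark}

\section{Large-time asymptotics and proof of Theorem~\ref{thm:geo}}\label{sec:asym}

Let $n$ be a large even integer, and set
\[
\tau=n^{-1/3},\qquad\mu_s=\lfloor-2x_sn^{2/3}\rfloor,\qquad\nu_r=\lfloor-2y_rn^{2/3}\rfloor+1 .
\]
Apply (F1) with $t=-2x_s\tau$ and $t'=1-2y_r\tau$. By the continuity of $\mathcal L$, the array
\begin{equation}\label{eq:Sn}
S^{(n)}_{sr}=n^{1/6}\Big(W[(0,\mu_s)\to(1,n+\nu_r-1)]-2\sqrt n-\frac{\nu_r-\mu_s}{\sqrt n}\Big)
\end{equation}
converges in law to $(\cS(x_s,y_r))_{s,r=1}^m$.

After relabelling the lines, the last passage values in \eqref{eq:Sn} are those of \eqref{eq:array} with $i_{s-1}=\mu_s-\mu_1$ and $j_r=n+\nu_r-\mu_1$. In the formulas of Section~\ref{sec:finite} we replace $f_s$ and $g_r$ by
\[
\frac{\mu_s}{\sqrt n}+n^{-1/6}f_s\qquad\text{and}\qquad2\sqrt n+\frac{\nu_r}{\sqrt n}+n^{-1/6}g_r .
\]
These lie in $O$ when $(f,g)$ stays in a compact set and $n$ is large.

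Substitute $w=-\sqrt n\,(1-\tau z)$ for every variable, including the $u_l$, and take $\delta=n^{1/6}$. Choose the contours so that $\widehat\Gamma$ becomes $\Gamma$ and $\gamma_l$ becomes the circle
\[
\Lambda_l^{(n)}=\{z:|1-\tau z|=1-\tau(\kappa+l)\}.
\]
This circle passes upward through $\kappa+l$. Put
\[
\ell(z)=\log(1-\tau z)+\tau z,\qquad\vartheta(z)=n\big(\ell(z)+\tau^2z^2/2\big).
\]
By Lemma~\ref{lem:fred} and Remark~\ref{rmk:inv}, $\widehat F$ becomes the determinant $F^{(n)}(f,g;\mathbf u)$ of Definition~\ref{def:F} on the contours $\Gamma,\Lambda_1^{(n)},\dots,\Lambda_m^{(n)}$, with the exponentials in \eqref{eq:phipsi} replaced by
\begin{equation}\label{eq:pre}
\varphi^{(n)}_s=e^{\vartheta/2-\mu_s\ell-f_sz},\qquad\psi^{(n)}_r=e^{\vartheta/2+\nu_r\ell+g_rz}.
\end{equation}
These are single valued because $n$ is even.

Each operation $\sD_{s,r}$ acquires a factor $n^{1/6}$ under this change of variables. A minor of order $k$ acquires $n^{k/6}$, which cancels the Jacobian of $g_J$. Propositions~\ref{prop:brown} and~\ref{prop:toep} therefore show that $S^{(n)}$ has density
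\begin{equation}\label{eq:Qn}
\det[\sP_{s,r}]_{s\in I,r\in J}\,F^{(n)}
\end{equation}
on any given bounded open set, for all large $n$.

\begin{lemma}[Gaussian bounds]\label{lem:gauss}
Let $(f,g)$ range over a compact subset of $\mathbb C^{2m}$. There are $C,c>0$ such that, for large $n$, the following functions have modulus at most $Ce^{-c|z|^2}$:
\begin{enumerate}[(i)]
\item $\varphi^{(n)}_s$ and $\psi^{(n)}_r$ on $\Gamma$;
\item $1/\varphi^{(n)}_s$ and $1/\psi^{(n)}_r$ on each $\Lambda^{(n)}_l$;
\item $\varphi^{(n)}_{s'}/\varphi^{(n)}_s$ for $s<s'$, and $\psi^{(n)}_r/\psi^{(n)}_{r'}$ for $r<r'$, on each $\Lambda^{(n)}_l$.
\end{enumerate}
Moreover, the functions \eqref{eq:pre} converge locally uniformly to the exponentials in \eqref{eq:phipsi}.
\end{lemma}

\begin{proof}
The last claim follows from the limits $\vartheta\to-z^3/3$, $\mu_s\ell\to x_sz^2$ and $\nu_r\ell\to y_rz^2$. In particular the functions in (i)--(iii) are bounded at the points $-\kappa$ and $\kappa+l$. The terms $f_sz$ and $g_rz$ contribute at most $e^{C|z|}$. Note also that $|\mu_s|\tau^2/2$ and $|\nu_r|\tau^2/2$ are at most $M+o(1)$.

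For $z=-\kappa+\ii t$, let $\varrho=1+\tau\kappa$. Then
\[
0\le\Re\ell(z)-\ell(-\kappa)=\tfrac12\log\big(1+\tau^2t^2/\varrho^2\big)\le\frac{\tau^2t^2}{2\varrho^2}.
\]
Consequently, for large $n$,
\[
\Re\vartheta(z)-\vartheta(-\kappa)\le\frac{n\tau^2t^2}2\big(\varrho^{-2}-1\big)\le-\frac\kappa2t^2 .
\]
Since $\kappa/4=M+1$, this proves (i).

On $\Lambda^{(n)}_l$ write $\kappa'=\kappa+l$ and $1-\tau z=\varrho e^{\ii\theta}$, where now $\varrho=1-\tau\kappa'$. Then
\[
\Re\ell(z)-\ell(\kappa')=\varrho(1-\cos\theta)=\frac{\tau^2|z-\kappa'|^2}{2\varrho}.
\]
This proves (iii), because $\tau^2(\mu_{s'}-\mu_s)$ and $\tau^2(\nu_{r'}-\nu_r)$ have positive limits. Finally,
\[
\Re\vartheta(z)-\vartheta(\kappa')=n\varrho(1-\cos\theta)\big(2-\varrho(1+\cos\theta)\big)\ge2n\varrho(1-\varrho)(1-\cos\theta)\ge\kappa'|z-\kappa'|^2 .
\]
Since $\kappa'/2\ge M+2$, this proves (ii).
\end{proof}

\begin{proposition}\label{prop:conv}
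The kernel $K$ of Definition~\ref{def:F} is trace class. The integral \eqref{eq:D} converges absolutely and is entire in $(f,g)$. For every polynomial $\mathsf M$ in the symbols $\sD_{s,r},\partial_{f_s},\partial_{g_r}$, we have $\mathsf MF^{(n)}\to\mathsf MF$ locally uniformly on $\mathbb C^{2m}$.
\end{proposition}

\begin{proof}
Parametrize each circle by arc length from $\kappa+l$, and extend the kernels by zero. All contours are then parametrized by $\R$. The arc length parameter is comparable to $|z-\kappa-l|$. Any two distinct contours, including $\Gamma\pm1$, are at distance at least one.

Consider one term of $A$ or $B$. Each of its variables carries one of the functions in Lemma~\ref{lem:gauss}. Because the indices in the term are monotone, an insertion with parameter $u$ multiplies the integrand either by $1$ or by
\[
\rho(u)=\frac{z'-u}{z-u}=1+\frac{z'-z}{z-u},
\]
where $z,z'$ are two of the variables. For $u\in\Gamma$ we have $|z-u\mp1|\ge c(1+|u|)/(1+|z|)$. Hence
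\begin{equation}\label{eq:rho}
|\rho(u\pm1)|\le C(1+|z|+|z'|),\qquad|\rho(u+1)-\rho(u-1)|\le\frac{C(1+|z|+|z'|)^3}{(1+|u|)^2}.
\end{equation}
By Lemma~\ref{lem:gauss}, the first bound in \eqref{eq:rho} and dominated convergence, the kernels $A$ and $B$ for $F^{(n)}$ converge in Hilbert--Schmidt norm to those for $F$. So $K$ is trace class. Moreover $F^{(n)}(f,g;\mathbf u)\to F(f,g;\mathbf u)$ for each fixed $\mathbf u$, and these functions are entire in $(f,g)$.

To dominate the $u$ integrals, fix $u_1,\dots,u_k\in\Gamma$. In every term of $A$ and $B$, replace the factor produced by the $l$th insertion by
\[
\rho(u_l-1)+t_l\big(\rho(u_l+1)-\rho(u_l-1)\big),\qquad t_l\in\mathbb C .
\]
The resulting determinant $Z(t_1,\dots,t_k)$ is entire. By \eqref{eq:rho} and Lemma~\ref{lem:gauss}, the Hilbert--Schmidt norms of $A$ and $B$ are bounded on the polydisc $|t_l|\le2(1+|u_l|)^2$. The bound is uniform in $n$ and in the $u_l$, and locally uniform in $(f,g)$. Thus $Z$ is uniformly bounded on this polydisc.

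The alternating sum in \eqref{eq:D} equals $\int_{[0,1]^k}\partial_{t_1}\cdots\partial_{t_k}Z\,\dd t$. By Cauchy's estimate it is at most $C\prod_l(1+|u_l|)^{-2}$. The same argument applies to $F$.

Dominated convergence now gives the convergence of each integral \eqref{eq:D}. These integrals are entire and locally uniformly bounded in $(f,g)$. By Vitali's theorem they converge locally uniformly, together with all their derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geo}]
Let $n\to\infty$ in \eqref{eq:weak} for the array $S^{(n)}$. The left side converges by \eqref{eq:Qn} and Proposition~\ref{prop:conv}. The right side converges because $S^{(n)}$ converges in law. So $(\cS(x_s,y_r))$ has density $Q_{I,J}$ on $\R^{2m}$.

For each fixed $f$, by (F3), there are almost surely no ties in \eqref{eq:H} and no $H_r$ has an atom. Hence the left side of \eqref{eq:geo}, tested against a continuous compactly supported function of $g_J$, is continuous in $(f,g_{J^c})$. The same is true of the right side. Thus \eqref{eq:geo} holds for every $f$ and every $g_{J^c}$.
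\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Let $S_{sr}=\cS(x_s,y_r)$ and $f_1=0$. We first identify the integrand in \eqref{eq:main}.

\begin{lemma}\label{lem:L}
As a function of $(g_2,\dots,g_m)$, the quantity $(\mathsf LF)(f,g)$ is the density of $(H_2,\dots,H_m)$ on the event
\[
\{H_1\le g_1\}\cap\{\alpha(r)\ne r\text{ for }2\le r\le m\}.
\]
In particular $\mathsf LF\ge0$.
\end{lemma}

\begin{proof}
Let $J\subset\{2,\dots,m\}$ and $J'=\{2,\dots,m\}\setminus J$. By Theorem~\ref{thm:geo}, the function $\prod_{r\in J'}\partial_{g_r}Q_{J,J}$ is the density of $(H_2,\dots,H_m)$ on the event that $H_1\le g_1$ and $\alpha(r)=r$ for all $r\in J$. By inclusion and exclusion, the required density is
\[
\sum_J(-1)^{|J|}\prod_{r\in J'}\partial_{g_r}\,Q_{J,J}=\det\big[\delta_{sr}\partial_{g_r}-\sP_{s,r}\big]_{s,r=2}^m\,F .
\]
Add to each row all later rows, and then to each column all later columns. This does not change the determinant. By \eqref{eq:P}, the new entry in position $(s+1,r+1)$ is
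\[
\sum_{l>\max(s,r)}\partial_{g_l}-(\sD_{m,r}-\sD_{s,r})=\sD_{s,r}-\sum_{r<l\le s}\partial_{g_l}.\qedhere
\]
\end{proof}

Next we describe this event in terms of the diagonal entries $S_{rr}$. For $2\le r\le m$, set
\[
b_r(f)=\max_{s<r}(f_s+S_{sr})-f_r .
\]
The first term depends only on $f_1,\dots,f_{r-1}$. So $b$ is a homeomorphism of $\R^{m-1}$ that preserves Lebesgue measure. Its inverse is computed recursively, in the same way as dual potentials are computed for a Monge transportation problem \cite{Hof}.

\begin{lemma}\label{lem:monge}
Suppose that there are no ties in \eqref{eq:H}. Then $\alpha(r)\ne r$ for all $r\ge2$ if and only if $S_{rr}<b_r(f)$ for all $r\ge2$. In that case $H_1=S_{11}$, and $H_r=f_r+b_r(f)$ for $r\ge2$.
\end{lemma}

\begin{proof}
If $S_{rr}<b_r(f)$, then $r$ is not the maximizer in $H_r$.

For the converse, (F2) shows that $S_{s'r}-S_{sr}$ is nondecreasing in $r$ when $s<s'$. Hence $\alpha$ is nondecreasing. Suppose that it has no fixed point in $\{2,\dots,m\}$. Then $\alpha(m)<m$. If $r\ge2$ and $\alpha(r+1)<r+1$, then $\alpha(r)\le r$, and so $\alpha(r)<r$. By downward induction, $\alpha(r)<r$ for all $r\ge2$. This gives $H_r=f_r+b_r(f)>f_r+S_{rr}$. Finally $\alpha(1)\le\alpha(2)=1$, so $H_1=S_{11}$.
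\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f'=(f_2,\dots,f_m)$ and $h'=(h_2,\dots,h_m)$, and let $\chi,\chi_0\in C_c(\R^{m-1})$. By Lemmas~\ref{lem:L} and~\ref{lem:monge},
\begin{align*}
\iint\chi(f')\chi_0(h')\,(\mathsf LF)(f,f+h)\,\dd h'\,\dd f'
&=\mathbb E\int\chi(f')\chi_0(b(f))\,\1_{S_{11}\le h_1}\prod_{r=2}^m\1_{S_{rr}<b_r(f)}\,\dd f'\\
&=\int\chi_0(h')\,\mathbb E\Big[\chi\big(b^{-1}(h')\big)\prod_{r=1}^m\1_{S_{rr}\le h_r}\Big]\dd h' .
\end{align*}
In the second step we used the measure preserving change of variables $h'=b(f)$. Since $\chi_0$ is arbitrary,
\[
\int\chi(f')\,(\mathsf LF)(f,f+h)\,\dd f'=\mathbb E\Big[\chi\big(b^{-1}(h')\big)\prod_{r=1}^m\1_{S_{rr}\le h_r}\Big]
\]
for almost every $h'$. Both sides are continuous in $h'$, the right side because the $S_{rr}$ have no atoms. So the identity holds for every $h$. Let $\chi$ increase to $1$. Since $\mathsf LF\ge0$, monotone convergence gives \eqref{eq:main}.
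\end{proof}

\begin{thebibliography}{99}
\bibitem{BLL} J. Baik, Y. Liao and Z. Liu, Periodic KPZ fixed point with general initial conditions, arXiv:2603.01964.
\bibitem{BL18} J. Baik and Z. Liu, Fluctuations of TASEP on a ring in relaxation time scale, \emph{Comm. Pure Appl. Math.} 71 (2018).
\bibitem{BL19} J. Baik and Z. Liu, Multipoint distribution of periodic TASEP, \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{BL21} J. Baik and Z. Liu, Periodic TASEP with general initial conditions, \emph{Probab. Theory Related Fields} 179 (2021).
\bibitem{BGW} A. Borodin, V. Gorin and M. Wheeler, Shift-invariance for vertex models and polymers, \emph{Proc. Lond. Math. Soc.} 124 (2022).
\bibitem{CS} S. Chatterjee and G. M. Sch\"utz, Determinant representation for some transition probabilities in the TASEP with second class particles, \emph{J. Stat. Phys.} 140 (2010).
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
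\bibitem{CQR} I. Corwin, J. Quastel and D. Remenik, Renormalization fixed point of the KPZ universality class, \emph{J. Stat. Phys.} 160 (2015).
\bibitem{Dau} D. Dauvergne, Hidden invariance of last passage percolation and directed polymers, \emph{Ann. Probab.} 50 (2022).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{DE} B. Derrida and M. R. Evans, Bethe ansatz solution for a defect particle in the asymmetric exclusion process, \emph{J. Phys. A} 32 (1999).
\bibitem{dGMW} J. de Gier, W. Mead and M. Wheeler, Transition probability and total crossing events in the multi-species asymmetric exclusion process, \emph{J. Phys. A} 56 (2023).
\bibitem{GQX} Y. Gu, J. Quastel and T. Xian, Height function covariance and point-to-line coalescence in the directed landscape, arXiv:2611.33444.
\bibitem{Hof} A. J. Hoffman, On simple linear programming problems, \emph{Proc. Sympos. Pure Math.} 7 (1963).
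\bibitem{JR} K. Johansson and M. Rahman, Multitime distribution in discrete polynuclear growth, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{Liao} Y. Liao, Multi-point distribution of discrete time periodic TASEP, \emph{Probab. Theory Related Fields} 182 (2022), arXiv:2011.07726.
\bibitem{Liu1} Z. Liu, Multipoint distribution of TASEP, \emph{Ann. Probab.} 50 (2022).
\bibitem{Liu2} Z. Liu, One-point distribution of the geodesic in directed last passage percolation, \emph{Probab. Theory Related Fields} 184 (2022).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik, The KPZ fixed point, \emph{Acta Math.} 227 (2021).
\bibitem{MFQR} G. Moreno Flores, J. Quastel and D. Remenik, Endpoint distribution of directed polymers in $1+1$ dimensions, \emph{Comm. Math. Phys.} 317 (2013).
\bibitem{Sche} G. Schehr, Extremes of $N$ vicious walkers for large $N$: application to the directed polymer and KPZ interfaces, \emph{J. Stat. Phys.} 149 (2012).
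\bibitem{Schu} G. M. Sch\"utz, Exact solution of the master equation for the asymmetric exclusion process, \emph{J. Stat. Phys.} 88 (1997).
\bibitem{TW} C. A. Tracy and H. Widom, On the asymmetric simple exclusion process with multiple species, \emph{J. Stat. Phys.} 150 (2013).
\bibitem{War} J. Warren, Dyson's Brownian motions, intertwining and interlacing, \emph{Electron. J. Probab.} 12 (2007).
\bibitem{Yang} C. N. Yang, Some exact results for the many-body problem in one dimension with repulsive delta-function interaction, \emph{Phys. Rev. Lett.} 19 (1967).
\end{thebibliography}
\end{document}
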